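\documentclass[english]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\SG}{\mathfrak{S}}
\newcommand{\ra}{\rightarrow}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\colim}{colim}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\title[The Tate conjecture in all codimensions]{On the Tate conjecture in all codimensions for holomorphic symplectic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Charles deduced Artin's conjecture on supersingular $K3$ surfaces from the Tate conjecture for divisors on reductions of holomorphic symplectic varieties. We treat cycles of every codimension on the four known deformation types. For excellent reductions in characteristic larger than the dimension, we show that the even cohomology of a supersingular variety is algebraic, whatever its Artin invariant, and that over a finite field the conjectures of Tate and Beilinson hold when the geometric Picard number is at least $5$. For the generalized Kummer type, we prove the Tate conjecture for all good reductions, with no condition on the prime or on the Picard number.
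\end{abstract}

\maketitle

\section{Introduction}

This paper concerns algebraic cycles of arbitrary codimension on reductions of irreducible holomorphic symplectic varieties. Charles proved in \cite{Ch13} that the second cohomology group of a supersingular $K3$ surface in characteristic $p\geq 5$ is spanned by divisors. Our first result is the analogous statement for the whole even cohomology of all known higher-dimensional examples.

The \emph{known types} are the deformation types $K3^{[n]}$ with $n\geq 1$, the generalized Kummer types $\mathrm{Kum}^n$ with $n\geq 2$, and O'Grady's types $\mathrm{OG}6$ and $\mathrm{OG}10$. Let $k$ be an algebraically closed field of characteristic $p$. Following \cite{Ya23, FHL26}, we call a smooth projective variety $X$ over $k$ \emph{excellent of known type} if it lifts, with a primitive polarization, to a finite extension of $W(k)$, in such a way that the geometric generic fiber is of known type and has the same Hodge numbers as $X$. It is \emph{supersingular} if its second crystalline cohomology group has a single slope.

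\begin{thm}\label{main}
Let $X$ be a supersingular excellent variety of known type, with $p>\dim X$. Then the rational Chow motive of $X$ is a direct sum of Tate motives and of Tate twists of $\h^1(E)$, where $E$ is a supersingular elliptic curve. In particular, the even $\ell$-adic and crystalline cohomology of any product of such varieties is spanned by algebraic cycles.
\end{thm}

This is the conjecture of Fu and Li \cite{FL21} for these varieties. Fu, Huang and Li proved it in \cite{FHL26} with three exceptions, which they reserve for a sequel: Artin invariant $3$ for $\mathrm{Kum}^n$, $4$ for $\mathrm{OG}6$ and $12$ for $\mathrm{OG}10$. These are the largest possible values. Our argument is insensitive to the Artin invariant, and it also applies in finite height.

\begin{thm}\label{five}
Let $k_0$ be a finite field of characteristic $p$. Let $Z$ be a product of smooth projective varieties over $k_0$, each of which becomes over $\overline k_0$ an excellent variety of known type, of dimension less than $p$ and Picard number at least $5$. Then for all $i$ and all $\ell\neq p$, the cycle class map
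$$CH^i(Z)\otimes\Q_\ell\ra H^{2i}(Z_{\overline k_0},\Q_\ell(i))^{\mathrm{Gal}(\overline k_0/k_0)}$$
is bijective, and $K_j(Z)$ is torsion for $j>0$.
\end{thm}

Surjectivity is the Tate conjecture, and the other two assertions are conjectures of Beilinson and Parshin. For one of the four types, we obtain the Tate conjecture with no hypothesis beyond good reduction.

\begin{thm}\label{kummer}
Let $X$ be a variety over a finite field $k_0$ of any characteristic. Assume that $X_{\overline k_0}$ has a smooth projective lift to a finite extension of $W(\overline k_0)$ whose geometric generic fiber is of type $\mathrm{Kum}^n$. Then $X$, and any product of such varieties, satisfies the Tate conjecture in every codimension.
\end{thm}

\noindent\textbf{Remark.} Theorem \ref{five} uses two recent preprints, which prove the Tate conjecture for abelian varieties over finite fields \cite{OA26a} and the algebraicity of the Kuga-Satake correspondence for $K3$ surfaces \cite{OA26b}. Theorem \ref{kummer} uses only the first, and only for powers of an abelian fourfold, a case also treated in \cite{Li26}. Theorem \ref{main} uses neither.

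\noindent\textbf{Remark.} One would like Theorem \ref{kummer} to hold for every deformation type. We do not prove this. For the other three known types, our results leave out Picard numbers at most $4$, small primes, and reductions that are not excellent.

\bigskip

Most earlier work deals with divisors. The theorem of Charles was extended to $K3$ surfaces in all characteristics in \cite{MP15, KM16, IIK21}, and the last of these papers also treats the square of a $K3$ surface. Further results on divisors are in \cite{Ya23, HYZ25}. In higher codimension the Lefschetz $(1,1)$ theorem is not available. We replace it with the following two results over $\C$.

\begin{thm}\label{isogeny}
Let $Y$ and $Y'$ be complex projective irreducible holomorphic symplectic varieties of the same known type. Assume that there is a Hodge isometry $H^2(Y,\Q)\simeq H^2(Y',\Q)$, and that $\NS(Y)$ contains a nonzero isotropic class. Then $Y$ and $Y'$ have isomorphic rational Chow motives.
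\end{thm}

\begin{thm}\label{kummot}
Let $Y$ be a complex projective variety of type $\mathrm{Kum}^n$, and let $J$ be the abelian fourfold attached to $H^3(Y)$. Then the homological motive of $Y$ is a direct summand of a sum of Tate twists of motives of powers of $J$.
\end{thm}

Without the assumption on $\NS(Y)$, Theorem \ref{isogeny} is known for $K3$ surfaces \cite{Hu19}, and in homological form for the type $K3^{[n]}$ \cite{Ma24}. Those proofs use sheaves. Ours connects $Y$ to $Y'$ by a chain of birational maps and Tate-Shafarevich twists of Lagrangian fibrations. The main observation, Proposition \ref{descent}, is that a projective twist is glued by translations of finite order, and that these act trivially on the motive of every fiber, however singular. It is a motivic form of the homotopy lemma of \cite{LN08}. The plan of lifting to a variety whose motive is controlled by a surface is that of \cite{FHL26}. There the lift must be geometrically related to a moduli space of sheaves, which is an integral condition on its Picard lattice. Theorem \ref{isogeny} makes a rational condition sufficient.

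Theorem \ref{kummot} builds on work of O'Grady, Markman, Voisin and Foster \cite{OG21, Ma23, Vo22, Fo24}, which concerns the part of the cohomology fixed by the group of translations. The new point is the treatment of the other eigenspaces.

\bigskip

Section \ref{reduction} deduces the first three theorems from the last two and from a lifting statement, which is proved in Section \ref{lifting}. Sections \ref{twists} and \ref{kum} contain the proofs of Theorems \ref{isogeny} and \ref{kummot}.

\section{Preliminary reductions}\label{reduction}

\subsection{Motives and standard models}

Chow groups and motives have rational coefficients. We say that a motive is \emph{generated by} a smooth projective variety $S$ if it is a direct summand of a finite sum of motives $\h(S^a)(j)$. If $Y$ and $S$ have good reduction and the Chow or homological motive of $Y$ is generated by $S$, then the same holds for the reductions, by specialization of correspondences \cite[20.3]{Fu98}.

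\begin{lem}\label{split}
Let $Y$ be a complex smooth projective variety and $A$ an abelian variety. If $H^*(Y,\Q)$ is spanned by the images of algebraic correspondences from powers of $A$, then the homological motive of $Y$ is generated by $A$.
\end{lem}

\begin{proof}
There is a morphism $u:M\ra\h(Y)$, with $M$ generated by $A$, that is surjective on cohomology. Its transpose $u^t$ is injective on cohomology. Homological motives generated by $A$ form a semisimple abelian category, by the theorems of Lieberman and Jannsen. Hence $u^tu\,s\,u^tu=u^tu$ for some morphism $s$, and $usu^t$ is the identity of $\h(Y)$.
\end{proof}

Write $q$ for the Beauville-Bogomolov form, $2n$ for the dimension and $b$ for the second Betti number. Each known type has a standard model $Y_S$, attached to any projective $K3$ or abelian surface $S$ as follows.
$$\begin{array}{c|c|c|c|c}
\text{type}&S&Y_S&D&b\\ \hline
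K3^{[n]}&K3&S^{[n]}&\langle 2-2n\rangle&23\\
\mathrm{Kum}^n&\text{abelian}&K_n(S)&\langle -2-2n\rangle&7\\
\mathrm{OG}10&K3&\widetilde M_S(2,0,-2)&\langle -2,-6\rangle&24\\
\mathrm{OG}6&\text{abelian}&\widetilde K_S(2,0,-2)&\langle -2,-2\rangle&8
\end{array}$$
For $n=1$ we take $D=0$ and $b=22$. The last two models are O'Grady's resolutions, for a generic polarization. In each case there is a Hodge isometry $H^2(Y_S,\Q)\simeq H^2(S,\Q)\oplus D$, where the rational quadratic space $D$ consists of Hodge classes \cite{Be83, PR13}. The Chow motive of $Y_S$ is generated by $S$; see \cite{dCM02, FTV19, FFZ21, Fl23} respectively.

For a complex projective $K3$ surface $S$ with Kuga-Satake variety $A$, it is proved in \cite{OA26b} that the Kuga-Satake embedding of the transcendental part of $H^2(S,\Q)$ into $H^2(A\times A,\Q)$ is algebraic. Transposing it and applying Lemma \ref{split}, we see that the homological motive of $S$ is generated by $A$. For quartics, Voisin's spreading argument \cite{Vo13} gives more; see \cite{La16} for a similar use of it.

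\begin{lem}\label{quartic}
The Chow motive of a smooth complex quartic surface is generated by its Kuga-Satake variety.
\end{lem}

\begin{proof}
Let $S$ be the generic quartic, over the function field $F$ of $|\OO_{\PP^3}(4)|$. Away from the diagonal, the fiber square of the universal quartic is a projective bundle over an open subset of $\PP^3\times\PP^3$. Hence $CH^2(S\times S)$ is spanned by the diagonal $\Delta$ and by $h_1^2,h_1h_2,h_2^2$, where the $h_i$ are the hyperplane classes. These four cycles are independent in cohomology, so $CH^2(S\times S)$ injects into cohomology.

The Kuga-Satake varieties form an abelian scheme over a finite \'etale cover of the space of smooth quartics \cite{De72}. Let $A$ be its generic fiber. Since $\overline F\simeq\C$, there are, over a finite Galois extension of $F$, a Chow motive $M$ generated by $A$ and morphisms $w:\h(S)\ra M$ and $u:M\ra\h(S)$ with $uw$ homologous to $\Delta$. The average of the Galois conjugates of $uw$ is defined over $F$, so it equals $\Delta$. Thus $\h(S)$ is a summand of the sum of the conjugates of $M$. This specializes to any smooth quartic, and every conjugate of $A$ specializes to its Kuga-Satake variety.
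\end{proof}

\subsection{Reduction of Theorems \ref{main} and \ref{five} to Theorem \ref{isogeny}}

Let $W=W(k)$, with fraction field $K$. A \emph{lift} is a smooth projective lift to a finite extension of $W$. Any variety over $\overline K$ is defined over a subfield isomorphic to $\C$, and we use this to apply results from complex geometry. The known types are stable under automorphisms of $\C$, since the standard models are.

Let $X$ be excellent of known type with $p>2n$. Let $h$ be the class of an ample line bundle on the lift given by the definition.

\begin{prop}\label{lift}
Let $N\subset\NS(X)_\Q$ be a subspace containing $h$, with $\dim N<b/2$. Then $X$ has a lift of the same deformation type to which a nonzero multiple of every class of $N$ extends.
\end{prop}

The proof is given in Section \ref{lifting}.

\begin{prop}\label{surface}
Assume that $X$ has Picard number $\rho\geq 5$. Then there are a lift of $X$, with geometric generic fiber $Y$, and a surface $S$ over $\overline K$ as in the table, with the following properties.
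\begin{enumerate}
\item The Chow motive of $Y$ is generated by $S$.
\item For every prime $\ell$, including $p$, the transcendental parts of $H^2(S,\Q_\ell)$ and $H^2(Y,\Q_\ell)$ are isomorphic as representations of an open subgroup of $\mathrm{Gal}(\overline K/K)$.
\item If $S$ is a $K3$ surface, it is a smooth quartic, except possibly when the type is $\mathrm{OG}10$ and $\rho=5$.
\end{enumerate}
\end{prop}

\begin{proof}
A lift carrying $h$ induces a form $q$ on $H^2(X,\Q_\ell(1))$ for $\ell\neq p$. By the Fujiki relation, $q(x)$ is determined by $h^{2n}$, $xh^{2n-1}$ and $x^2h^{2n-2}$. So $q$ is the same for all such lifts of the given type, and it is rational on $\NS(X)_\Q$. It has signature $(1,\rho-1)$ there by the Hodge index theorem. Recall that an indefinite rational form is isotropic if its rank is at least $5$, and hence represents every nonzero number if its rank is at least $4$.

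We first find a subspace $N$ as in Proposition \ref{lift} which contains a nonzero isotropic vector and a copy of $D$. For the types $K3^{[n]}$ and $\mathrm{OG}10$, any subspace of dimension $\min(\rho,6)$ containing $h$ will do. It even contains $D\oplus\langle4\rangle$, outside the exceptional case in (3).

For the other types, write $\NS(X)_\Q=U\oplus N_0$, with $U$ a hyperbolic plane and $N_0$ negative definite of rank at least $3$. As $U$ represents $q(h)$, Witt's theorem allows us to assume $h\in U$. For $\mathrm{Kum}^n$, take $N=U$. For $\mathrm{OG}6$, the form $N_0\oplus\langle2,2\rangle$ is isotropic, so there is a nonzero $w\in N_0$ such that $D$ represents $q(w)$. Then $D$ embeds in $N=U\oplus\Q w$.

Let $Y$ be given by Proposition \ref{lift}, and let $H$ be the orthogonal of $D$ in $H^2(Y,\Q)$. By Witt cancellation, $H$ is isometric to the rational second cohomology of a $K3$ surface or of a two-dimensional torus. Choose an isometry. By the surjectivity of the period map, it defines a surface $S$ with a Hodge isometry $H^2(S,\Q)\simeq H$. This surface is projective, as $H$ contains a positive Hodge class. Theorem \ref{isogeny} gives $\h(Y)\simeq\h(Y_S)$, whence (1). The Hodge isometry between the transcendental parts is a motivated cycle by \cite{An96, An96b}, whence (2).

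Finally, suppose that $H$ contains a Hodge class of square $4$. We may send it to a primitive vector $l$ of the $K3$ lattice, and then modify the isometry by any rational point of $O(l^\perp)$. These points have dense orbits in the period domain of $l^\perp$, in which the smooth quartics fill a nonempty open set. This gives (3).
\end{proof}

By (2), an open subgroup of inertia acts trivially on $H^2(S,\Q_\ell)$ for $\ell\neq p$. If $S$ is abelian, the same then holds for $H^1(S,\Q_\ell)$, and $S$ has potentially good reduction. If $S$ is a $K3$ surface, its Kuga-Satake variety has potentially good reduction \cite[\S6]{De72}.

\begin{proof}[Proof of Theorem \ref{main}]
The type $K3^{[n]}$ is covered by \cite{FL21, FHL26}, so we consider the other three. We have $\rho=b\geq7$ by the theorem on divisors \cite[Theorem 4.13]{FHL26}. Let $S$ be as in Proposition \ref{surface}.

If $S$ is abelian, it has a smooth reduction $S_0$. If the type is $\mathrm{OG}10$, then $S$ is a quartic and $p\geq 11$. By \cite[Theorem 1.1]{Mt15}, a $K3$ surface with unramified cohomology and a polarization of degree less than $p-4$ has, after a finite extension, a smooth proper model which is an algebraic space. So we again get a smooth reduction $S_0$, and correspondences specialize as before.

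In both cases $\h(X)$ is generated by $S_0$, and $S_0$ is supersingular by (2) for $\ell=p$ and the crystalline comparison theorem. A supersingular $K3$ surface in characteristic at least $5$ has a Tate motive \cite{Ch13, Fa02}. A supersingular abelian surface is isogenous to $E^2$. As $\h^1(E)^{\otimes2}\simeq\Q(-1)^{\oplus4}$, every motive generated by $E$ has the stated form; see \cite{FL21}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{five}]
By \cite{OA26a}, abelian varieties over finite fields satisfy the Tate conjecture in every codimension. Frobenius acts semisimply on their cohomology. Both properties pass to any variety whose homological motive is generated by an abelian variety over $\overline k_0$.

Let $X$ be a factor of $Z_{\overline k_0}$, and let $S$ be as in Proposition \ref{surface}. The homological motive of $X$ is generated by the reduction of $S$ if $S$ is abelian, and by the reduction of its Kuga-Satake variety otherwise. So $X$ and $Z$ satisfy the Tate conjecture. In particular $b-\rho$ is even, which rules out the exception in (3). By Lemma \ref{quartic}, the Chow motive of $X$ is then generated by an abelian variety, and so is that of $Z$ over a finite extension of $k_0$.

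Kahn proves in \cite{Ka03} that on a variety over a finite field with such a Chow motive, the Tate conjecture implies that rational and numerical equivalence agree and that the higher $K$-groups are torsion. The first assertion gives the injectivity of the cycle class map. All these statements descend to $k_0$ by taking norms.
\end{proof}

\subsection{Reduction of Theorem \ref{kummer} to Theorem \ref{kummot}}

\begin{proof}[Proof of Theorem \ref{kummer}]
Let $Y$ be the geometric generic fiber of the lift. By \cite{Ma23}, there is an isomorphism $H^1(J,\Q)(-1)\simeq H^3(Y,\Q)$ induced by an algebraic cycle. Hence $J$ has potentially good reduction. By Theorem \ref{kummot}, the homological motive of $X_{\overline k_0}$ is generated by the reduction of $J$. We conclude as in the first paragraph of the preceding proof.
\end{proof}

\section{Deformation theory and lifting of line bundles}\label{lifting}

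In this section, $X$ is excellent of known type and $p>2n$. The arguments are those of Deligne and Ogus \cite{De81, Og79}, and versions of them appear in \cite{Ch13, Ya23, FHL26}. We give them in the form we need.

\subsection{The deformation space}

\begin{lem}\label{basic}
The Hodge to de Rham spectral sequence of $X$ degenerates, and $H^0(X,\Omega^2)$ is spanned by a nondegenerate form $\sigma$. The pairing
$$H^1(X,T_X)\times H^1(X,\Omega^1)\ra H^2(X,\OO)$$
is perfect. The universal deformation ring of $X$ is $R=W[[t_1,\ldots,t_{b-2}]]$.
\end{lem}

\begin{proof}
Let $Y$ be the geometric generic fiber of the given lift. The equality of Hodge numbers implies the degeneration, and shows that the crystalline cohomology of $X$ is torsion-free. The Fujiki relation reads
$$\int x_1\cdots x_{2n}=c\sum\prod q(x_i,x_j),$$
where the sum runs over the partitions of $\{1,\ldots,2n\}$ into pairs and $c$ is $1$, $n+1$ or $4$. For the known types, $c$ and the discriminant of $q$ are prime to $p$.

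By \cite[Theorem 14.6]{BMS18}, $H^2_{crys}(X/W)$ is obtained from $H^2(Y,\Z_p)$ through the Breuil-Kisin tensor functor. So $q$ induces a perfect form on it, which satisfies the Fujiki relation and is compatible with Frobenius. By Mazur's description of the Hodge filtration, $F^1=(F^2)^\perp$ in $H^2_{dR}(X/k)$.

Let $\sigma$ span $F^2$, and choose $y$ with $q(\sigma,y)=1$. For $\alpha,\beta\in F^1$ we get
$$\int\sigma^ny^n=c\,n!,\qquad\int\sigma^{n-1}y^{n-1}\alpha\beta=c\,(n-1)!\,q(\alpha,\beta).$$
Thus $\sigma^n$ is a nonzero section of the trivial bundle $\omega_X$, and $\sigma$ is nondegenerate. Contraction with $\theta\in H^1(X,T_X)$ is a derivation of Hodge cohomology. Applying it to the identity $\sigma^n\alpha y^{n-1}=0$ gives $q(\theta\sigma,\alpha)+q(\sigma,\theta\alpha)=0$. Since $q$ is perfect on $F^1/F^2$, the pairing of the lemma is perfect.

Finally $H^0(X,T_X)=0$ and $h^1(X,T_X)=b-2$, so $R$ exists and is a quotient of $W[[t_1,\ldots,t_{b-2}]]$. As in \cite[2.2]{Ch13}, the unobstructedness of $Y$ shows that $R[1/p]$ has dimension at least $b-2$. So $R$ is the whole power series ring.
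\end{proof}

\subsection{Proof of Proposition \ref{lift}}

Choose line bundles $L_1,\ldots,L_r$ whose classes form a basis of $N$, where $L_1$ comes from the ample line bundle on the given lift. The locus where $L_i$ deforms is defined by one equation $f_i\in R$. Let $B$ be an irreducible component of $\{f_1=0\}$ containing the given lift, with its reduced structure. The universal deformation algebraizes over $B$. Its fibers of characteristic zero have the same type as $Y$. By semicontinuity, the Hodge numbers are constant on $B$. Hence Hodge cohomology is free and commutes with base change, and all fibers satisfy the assertions of Lemma \ref{basic} on the spectral sequence, on $\sigma$ and on the pairing.

Let $B'$ be a reduced irreducible component of $\{f_2=\cdots=f_r=0\}$ in $B$. Its dimension $d$ is at least $b-1-r$. It suffices to show that $p\neq0$ on $B'$, since $B'$ then has a point with values in a finite extension of $W$.

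Suppose that $p=0$ on $B'$. Let $F$ be a separable closure of the function field of $B'$, and $X_F$ the corresponding fiber. We have $[F:F^p]=p^d$, so $\Theta=\mathrm{Der}(F)$ has dimension $d$. By universality, the Kodaira-Spencer map embeds $\Theta$ in $H^1(X_F,T)$. Let $C\subset H^2_{dR}(X_F/F)$ be the span of the classes of line bundles, and $\overline C$ its image in $H^1(X_F,\Omega^1)$. Chern classes are horizontal, so $\Theta$ is orthogonal to $\overline C$, and
\begin{equation}\label{bound}
d\leq b-2-\dim\overline C.
\end{equation}
In particular $\dim\overline C<r$.

We claim that $\sigma\in C$. As $H^1(\OO)=0$, the Picard group is unchanged over $\overline F$, and we may check the claim there. Let $Z^1$ be the sheaf of closed $1$-forms. The vanishing of $H^0(\Omega^1)$ and $H^1(\OO)$ gives injections
$$\Pic/p\hookrightarrow H^1(Z^1)\hookrightarrow H^2_{dR}.$$
Let $c_i$ be the classes of a basis of $\Pic/p$, and $\overline c_i$ their images in $H^1(\Omega^1)$. There are at least $r$ of them, so there is a shortest nontrivial relation $\sum a_i\overline c_i=0$, with one coefficient equal to $1$. Then $\sum a_ic_i$ is a multiple of $\sigma$. If it were zero, the Cartier operator would give $\sum a_i^{1/p}\overline c_i=0$. By minimality all $a_i$ would lie in $\mathbb F_p$, contradicting the injectivity above. This proves the claim.

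The space $C$ is stable under the Gauss-Manin connection. Hence $\theta\mapsto\theta\sigma$ embeds $\Theta$ in $\overline C$. With (\ref{bound}), this gives $2d\leq b-2$. As $d\geq b-1-r$, we get $r\geq b/2$, a contradiction. \qed

\section{Twists of Lagrangian fibrations and proof of Theorem \ref{isogeny}}\label{twists}

From now on we work over $\C$.

\subsection{Descent of relative motives}

For a variety $B$, let $DM(B)$ be the stable $\infty$-category of \'etale motives over $B$ with rational coefficients \cite{Ay14, CD19}. It has the six operations and satisfies \'etale descent. The pullbacks to all geometric points of $B$ form a conservative family, and Chow motives embed fully faithfully in $DM(\C)$.

\begin{prop}\label{descent}
Let $\pi:Y\ra B$ and $\pi':Y'\ra B$ be flat morphisms of smooth projective varieties. Let $G$ be a separated commutative \'etale group scheme of finite type over $B$ acting on $Y$. Assume that $Y'\simeq I\times^GY$ over $B$ for a $G$-torsor $I$, and that $G_s$ acts on $Y_s$ through $\Aut^0(Y_s)$ for every $s\in B(\C)$. Then $\h(Y)\simeq\h(Y')$.
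\end{prop}

\begin{proof}
The assumption on $G_s$ extends to all geometric points $s$. Indeed, the automorphisms of fibers whose graph has the Hilbert polynomial of the diagonal form a $B$-scheme of finite type. The union of the identity components of its fibers is constructible (EGA IV, 9.7.12). Its inverse image in $G$ contains all closed points, so it is all of $G$.

Next we show that every $g\in G_s$ acts trivially on the motive $M(Y_s)$. Choose a smooth connected affine curve $C\ra\Aut^0(Y_s)$ with points $c_0\mapsto1$ and $c_1\mapsto g$. The morphism $z=[c_1]-[c_0]:\Q\ra M(C)$ factors through the reduced motive of $C$, whose $m$-th symmetric power vanishes for large $m$ \cite{Gu06}. Hence $z^{\otimes m}=0$, as in Voevodsky's nilpotence theorem. Composing $z^{\otimes m}\otimes\mathrm{id}$ with the iterated action $C^m\times Y_s\ra Y_s$, we find $(g-1)^m=0$ on $M(Y_s)$. As $g$ has finite order, it acts as the identity.

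For a separated morphism of finite type $u:V\ra B$, put $\mathcal M(V)=u_!\Q\in DM(B)$. This is covariant for \'etale morphisms over $B$ and commutes with base change on $B$. If $V_\bullet$ is the \v Cech nerve of an \'etale cover of $V$, then $\colim\mathcal M(V_\bullet)\simeq\mathcal M(V)$.

Consider the stack $\mathcal Z=[Y/G]$. Both $Y$ and $Y'$ are $G$-torsors over $\mathcal Z$, and $Y\times_{\mathcal Z}Y'=I\times_BY$. Let $Y_\bullet$ and $Y'_\bullet$ be their \v Cech nerves. Each row and each column of the bisimplicial scheme $Y_i\times_{\mathcal Z}Y'_j$ is the \v Cech nerve of an \'etale cover of $Y_i$ or of $Y'_j$. Computing the colimit in two ways gives
$$\colim\mathcal M(Y_\bullet)\simeq\colim\mathcal M(Y'_\bullet).$$

At a geometric point $s$, the map $\mathcal M(Y)\ra\colim\mathcal M(Y_\bullet)$ becomes the map from $M(Y_s)^\vee$ to its coinvariants under the finite group $G_s$. With rational coefficients, the coinvariants are the image of the averaging projector, which is the identity. So this map is an isomorphism at every geometric point, and hence in $DM(B)$. The same holds for $Y'$, whose geometric fibers are equivariantly isomorphic to those of $Y$. Thus $\pi_*\Q\simeq\pi'_*\Q$, and we push forward to a point.
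\end{proof}

\subsection{Tate-Shafarevich twists}

Let $\pi:Y\ra B=\PP^n$ be a Lagrangian fibration of a projective irreducible holomorphic symplectic variety, with symplectic form $\sigma$. Put $f=\pi^*c_1(\OO(1))$. By theorems of Matsushita, $\pi$ is flat and $R^i\pi_*\OO_Y\simeq\Omega^i_B$; see \cite{Ms05}.

In this subsection, sheaves are taken in the analytic topology. Through $\sigma$, a local $1$-form $\alpha$ on $B$ gives a vector field $v_\alpha$ tangent to the fibers. Let $\exp(\alpha)$ be its flow at time $1$, which acts by translation on the smooth fibers. This defines a homomorphism from $\Omega^1_B$ to the sheaf of automorphisms of $Y$ over $B$. Denote its image by $\mathcal T$.

Let $(U_i)$ be the standard cover of $\PP^n$, let $\alpha_{ij}=d\log(x_i/x_j)$, and put $V_i=\pi^{-1}(U_i)$. Gluing the $V_i$ by the maps $\exp(t\alpha_{ij})$ gives a smooth proper family $(Y_t)_{t\in\C}$ of manifolds over $B$, with $Y_0=Y$. This is the Tate-Shafarevich family, which coincides with the degenerate twistor family \cite{AR21}. All its members are K\"ahler \cite{SV24, Ab24}.

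We identify $H^2(Y_t)$ with $H^2(Y)$ by parallel transport, which is compatible with restriction to each $V_i$. The gluing maps preserve $\sigma$, so it defines a symplectic form $\sigma_t$ on $Y_t$. On the total space of the family, the pullbacks of $\sigma$ to the charts $V_i\times\C$ differ by $\pm dt\wedge\pi^*\alpha_{ij}$. Therefore
$$[\sigma_t]=[\sigma]+ctf$$
for a constant $c\neq0$.

For a rational class $a$ orthogonal to $f$, consider the Eichler transvection
$$E(f,a):y\mapsto y+q(y,f)a-q(y,a)f-\tfrac12q(a,a)q(y,f)f.$$
It is a rational isometry, and it sends $[\sigma]$ to $[\sigma]-q(\sigma,a)f$.

\begin{prop}\label{twist}
Choose $t$ with $[\sigma_t]=E(f,a)[\sigma]$. Then $Y'=Y_t$ is projective, and $\h(Y')\simeq\h(Y)$.
\end{prop}

\begin{proof}
We may replace $a$ by its component in the transcendental part $T$ of $H^2(Y,\Q)$. We will construct the data of Proposition \ref{descent}.

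First, $T$ restricts to zero on every fiber $Y_s$. Indeed, $H^0(B,R^2\pi_*\OO)=0$, so $H^2(Y,\OO)$ maps to zero on a resolution $\widetilde Y_s$ of the reduced fiber. The kernel of $H^2(Y,\Q)\ra H^2(\widetilde Y_s,\Q)$ is then a Hodge substructure containing $T$. It equals the kernel of $H^2(Y,\Q)\ra H^2(Y_s,\Q)$ by \cite[8.2.7]{De74}.

Let $h$ be an ample class on $Y$. The class $h'=E(f,a)h$ is a Hodge class on $Y'$, and $h'-h$ lies in $T+\Q f$. Choose line bundles $L$ on $Y$ and $L'$ on $Y'$ with classes $mh$ and $mh'$. Since $R^2\pi_*\Z$ is constructible, we can take $m>0$ so divisible that on each $V_i$ the bundle $L'\otimes L^{-1}$ has zero class in $R^2\pi_*\Z$. Locally on $B$, its class in $R^1\pi_*\OO^*$ then comes from $R^1\pi_*\OO$ through the exponential sequence.

\bigskip

Contracting $v_\alpha$ with $c_1(L)$ defines a map $\phi:\Omega^1_B\ra R^1\pi_*\OO$. It is an isomorphism over the smooth locus of $\pi$. Its source and target are isomorphic vector bundles on $\PP^n$, so it is an isomorphism everywhere. With a suitable normalization of $\phi$, the image of $\phi(\alpha)$ in $R^1\pi_*\OO^*$ is the class of $\exp(\alpha)^*L\otimes L^{-1}$. To see this, note that the family $\exp(z\alpha)^*L\otimes L^{-1}$, for $z\in\C$, comes locally from a holomorphic family $\xi(z)$ of sections of $R^1\pi_*\OO$ with $\xi(0)=0$. The theorem of the square gives $\xi(z)=z\phi(\alpha)$ on the smooth fibers, and hence everywhere.

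Let $\mathcal G\subset\mathcal T$ be the stabilizer of the class of $L$ in $R^1\pi_*\OO^*$. Let $\mathcal I$ be the sheaf of isomorphisms from $Y$ to $Y'$ over open subsets of $B$ which locally differ from the inclusions $V_i\subset Y'$ by sections of $\mathcal T$, and which carry the class of $L'$ to that of $L$. As $\phi$ is surjective, $\mathcal I$ has sections locally. So it is a $\mathcal G$-torsor. In particular $L'$ is relatively ample, and $Y'$ is projective.

\bigskip

It remains to see that $\mathcal G$ and $\mathcal I$ are algebraic. The isomorphisms from $(Y_s,L)$ to $(Y'_s,L')$ form a $B$-scheme of finite type, with finite fibers over the smooth locus of $\pi$. So do the automorphisms of $(Y_s,L)$. Let $j:B^\circ\ra B$ be a dense Zariski open subset of the smooth locus over which the reductions of both schemes are finite \'etale. The sheaves $j^*\mathcal I$ and $j^*\mathcal G$ are locally constant, so they are represented by unions $I^\circ$ and $G^\circ$ of components of these covers.

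The sheaf $\mathcal G$ is the image of $R^1\pi_*\Z$ under $\exp\circ\,\phi^{-1}$, and it injects into $j_*j^*\mathcal G$. As the image of a morphism between algebraically constructible sheaves, it is algebraically constructible. So is the torsor $\mathcal I$.

Now $j_*j^*\mathcal I$ is the sheaf of sections of the \'etale locus $I^+$ of the normalization of $B$ in $I^\circ$. The subsheaf $\mathcal I$ defines an analytically open subset $I$ of $I^+$. Over each stratum of a fine enough algebraic stratification of $B$, the scheme $I^+$ is finite \'etale and $I$ is a union of components. Thus $I$ is constructible, hence Zariski open. We define $G$ in the same way.

The group law, the torsor structure, and the evaluation maps $G\times_BY\ra Y$ and $I\times_BY\ra Y'$ are holomorphic maps of smooth varieties which are algebraic over $B^\circ$. Hence they are algebraic, and $Y'\simeq I\times^GY$. Every element of $G_s$ is the flow of a vector field, so it lies in $\Aut^0(Y_s)$. Proposition \ref{descent} applies.
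\end{proof}

\subsection{From twists to isometries}

\begin{lem}\label{generate}
Let $V=U\oplus V_0$ be a nondegenerate rational quadratic space, where $U$ is a hyperbolic plane spanned by isotropic vectors $e$ and $f$. Then $O(V)$ is generated by $O(U)$ and the transvections $E(e,a)$ and $E(f,a)$ with $a\in V_0$.
\end{lem}

\begin{proof}
This goes back to Eichler. It is enough to obtain the reflection in each anisotropic vector $v$. If $q(v,f)\neq0$, some $E(f,a)$ moves $v$ into $U$. Otherwise $v\in\Q f+a$ with $a\in V_0$ anisotropic. The group $SO(U\oplus\Q a)\simeq PGL_2(\Q)$ is generated by $SO(U)$ and its two root subgroups, which consist of transvections. As $O(U)$ contains a reflection, we obtain all of $O(U\oplus\Q a)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{isogeny}]
Let $\Lambda$ be the Beauville-Bogomolov lattice. Choose markings of $Y$ and $Y'$ in the same connected component $\mathfrak M$ of the moduli space of marked manifolds. The period map of $\mathfrak M$ is surjective, and manifolds with the same period are bimeromorphic; see \cite{Ma11}. Birational projective irreducible holomorphic symplectic varieties have isomorphic Chow motives \cite{Ri14}. So each period $x$ orthogonal to a positive rational class determines a motive $\h(x)$.

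Let $f\in\Lambda_\Q$ be nonzero, isotropic and orthogonal to such an $x$. Reflections in prime exceptional divisors are monodromy operators fixing $x$, and they bring $\pm f$ into the closure of the birational K\"ahler cone \cite[\S6]{Ma11}. For the known types, such a class defines a Lagrangian fibration over $\PP^n$ on a birational model \cite{Ms17, MR21, MO22}. Thus some point of $\mathfrak M$ with period $x$ has a Lagrangian fibration whose class is proportional to $f$. Its twists lie in $\mathfrak M$. Proposition \ref{twist} gives
\begin{equation}\label{step}
\h(E(f,a)x)\simeq\h(x)\qquad\text{for all rational }a\in f^\perp.
\end{equation}

Now let $x$ be the period of $Y$, and choose a hyperbolic plane $U\subset\NS(Y)_\Q$. Let $g\in O(\Lambda_\Q)$, and let $s$ be one of the generators in Lemma \ref{generate}. If $s\in O(U)$, then $gsx=gx$. Otherwise $gsg^{-1}$ is a transvection along an isotropic vector of $gU$, which is orthogonal to $gx$, and (\ref{step}) gives $\h(gsx)\simeq\h(gx)$. By induction on word length, $\h(gx)\simeq\h(x)$ for every $g$. The period of $Y'$ is of the form $gx$.
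\end{proof}

\section{Proof of Theorem \ref{kummot}}\label{kum}

Put $m=n+1$. For an abelian surface $A$, the group $\Gamma=A[m]$ acts by translations on the generalized Kummer variety $K=K_n(A)\subset A^{[m]}$. It is the group of automorphisms acting trivially on $H^2$ and $H^3$, and it deforms to every manifold $Y$ of type $\mathrm{Kum}^n$ \cite{BNS11, HT13}. We use complex coefficients, and write $H^*(Y)_\chi$ for the eigenspace of a character $\chi$ of $\Gamma$.

Fix a projective $Y$, with its fourfold $J$. For a smooth projective variety $V$, let $\mathcal A(V)\subset H^*(V)$ be the span of the images of algebraic correspondences from powers of $J$. These are graded subalgebras. They contain the algebraic classes and are preserved by algebraic correspondences. By Lemma \ref{split}, we must show that $\mathcal A(Y)=H^*(Y)$.

\subsection{The invariant part}

We use the following results.
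\begin{enumerate}
\item The Kuga-Satake variety of $Y$ is isogenous to a power of $J$ \cite{OG21}, and the Kuga-Satake correspondence of $Y$ is algebraic \cite{Vo22}. The Lefschetz standard conjecture holds for $Y$ in degree $2$ \cite{Fo24}.
\item Let $M_0=A^{[m]}\times\widehat A$, a moduli space of sheaves on $A$ with universal sheaf $\mathcal U$. Let $\mathcal E$ be the relative $\mathcal Ext^1$ sheaf of the two pullbacks $\mathcal U_1,\mathcal U_2$ over $M_0\times M_0$, and put $\kappa(\mathcal E)=\ch(\mathcal E)\exp(-c_1(\mathcal E)/\mathrm{rk}\,\mathcal E)$. Then $M_0$ deforms to $M=(Y\times J')/\Gamma$, where $J'$ is isogenous to $J$ and $\Gamma$ acts on it by translations. The sheaf $\mathcal E$ deforms to a twisted sheaf on $M\times M$, so the parallel transport of $\kappa(\mathcal E)$ is algebraic \cite[\S\S12--13]{Ma23}; see also \cite{Fo24}.
\end{enumerate}
The next argument follows \cite{CM13, Fo24}.

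\begin{lem}\label{invariant}
We have $H^*(Y)^\Gamma\subset\mathcal A(Y)$.
\end{lem}

\begin{proof}
Transposing the Kuga-Satake correspondence gives $H^{4n-2}(Y)\subset\mathcal A(Y)$, and then $H^2(Y)\subset\mathcal A(Y)$ by (1). Since $H^*(M)=H^*(Y)^\Gamma\otimes H^*(J')$, the algebra $\mathcal A(M)$ contains $H^{\leq2}(M)$, and it suffices to show that $\mathcal A(M)=H^*(M)$.

Transport $\mathcal A(M)$ to a subalgebra $\mathcal A$ of $H=H^*(M_0)$. By hard Lefschetz, $\mathcal A$ contains the cohomology in the top three degrees. It is stable under the correspondence $\kappa(\mathcal E)$. Hence the image of $\kappa(\mathcal E)$ in $(H/H^{>2})\otimes H$ lies in the subalgebra $(H/H^{>2})\otimes\mathcal A$. The images of $c_1(\mathcal E)$ and $\ch(\OO_\Delta)$ lie there for degree reasons. So does the image of
$$\ch(\OO_\Delta)-\ch(\mathcal E)=\int_A\ch(\mathcal U_1)^\vee\ch(\mathcal U_2)=\sum_i\pm\Big(\int_Ae_i\ch(\mathcal U)^\vee\Big)\otimes\Big(\int_Ae_i^*\ch(\mathcal U)\Big),$$
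where $(e_i)$ and $(e_i^*)$ are dual homogeneous bases of $H^*(A)$.

The first factors are linearly independent modulo $H^{>2}$. Indeed, the map $e\mapsto\int_Ae\ch(\mathcal U)^\vee$ induces an isomorphism $H^{odd}(A)\ra H^1(M_0)$. On the kernel of its component $H^{even}(A)\ra H^0(M_0)$, its component in $H^2(M_0)$ is the Mukai map, which is injective. Hence all the second factors lie in $\mathcal A$. Their homogeneous components generate $H$ \cite{Ma02}.
\end{proof}

\subsection{The other eigenspaces}

Let $P\subset A^m$ be the kernel of the sum map, with its action of the symmetric group $\SG$ on $m$ letters. For $g\in\SG$, let $|g|$ be $m$ minus the number of cycles of $g$. By \cite{FTV19}, $H^*(K)$ is isomorphic to the orbifold cohomology ring
$$\Big(\bigoplus_{g\in\SG}H^{*-2|g|}(P^g)\Big)^{\SG}.$$
The isomorphism is given by incidence correspondences, so it is $\Gamma$-equivariant. Filter this ring by $|g|$. In the associated graded ring, the product of classes on $P^g$ and $P^h$ is zero unless $|gh|=|g|+|h|$. In that case $P^{gh}=P^g\cap P^h$, and it is the product of their restrictions.

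\begin{lem}\label{cyclic}
Let $\chi$ have order $d$, and put $r=m/d$. Then $H^*(Y)_\chi$ is generated as a module over $H^*(Y)^\Gamma$ by one element, of degree $2(m-r)$.
\end{lem}

\begin{proof}
We may take $Y=K$ and work in the associated graded ring. If $g$ has cycle lengths $\lambda_i$, then $P^g=\{(x_i):\sum\lambda_ix_i=0\}$. Its group of components is $A[e]$, where $e$ is the greatest common divisor of the $\lambda_i$, and $\Gamma$ maps onto it by multiplication by $m/e$. So $H^*(P^g)_\chi=0$ unless $d$ divides $e$. In that case $H^*(P^g)_\chi$ is the image of $H^*(A^m)$, multiplied by the locally constant function
$$u_g=\chi'\Big(\sum(\lambda_i/d)x_i\Big),$$
where $\chi'$ is the character of $A[d]$ with $\chi'(r\gamma)=\chi(\gamma)$. The $u_g$ are compatible with conjugation and restriction. Let $z$ be the sum of the $u_g$ over all $g$ of cycle type $(d^r)$. We show that $z$ is a generator.

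The space $H^*(K)_\chi$ is spanned by symmetrizations of classes
$$x=u_g\cdot\mathrm{pr}_{i_1}^*\alpha_1\cdots\mathrm{pr}_{i_s}^*\alpha_s\in H^*(P^g),\qquad\alpha_j\in H^*(A),$$
where the $i_j$ lie in distinct cycles of $g$, of lengths $d\mu_j$, and all other cycles have length $d$. We argue by induction on $s$. For $s=0$ we get a multiple of $z$.

For $s>0$, choose a permutation $h$ with disjoint cycles of lengths $\mu_j$ through the $i_j$, fixing all other letters. Let $y\in H^*(K)^\Gamma$ be the symmetrization of $\prod\mathrm{pr}_{i_j}^*\alpha_j\in H^*(P^h)$. Then $yz$ is the symmetrization of a sum of classes on $P^{hg_0}$, over the $g_0$ of type $(d^r)$ with $|hg_0|=|h|+|g_0|$. In each term, the $j$-th cycle of $h$ joins $\mu_j$ cycles of $g_0$. If the $i_j$ lie in distinct cycles of $hg_0$, the term is conjugate to $x$. This happens at least once, because $\sum\mu_j\leq r$. The other terms are of the same form as $x$ with a smaller $s$. So $yz$ is a positive multiple of the symmetrization of $x$, plus terms covered by the induction hypothesis.
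\end{proof}

\subsection{An unobstructed projective bundle}

It remains to show that these generators are algebraic.

\begin{prop}\label{bundle}
There is a vector bundle $F$ on $K$ with $H^2(K,\mathcal End_0F)=0$ such that, for every nontrivial $\chi$ of order $d$, the class $\ch(F)$ has a nonzero component in $H^{2(m-m/d)}(K)_\chi$.
\end{prop}

\begin{proof}
By \cite{Ha01, BKR01}, there is a subscheme of $K\times P$, finite and flat over $K$, such that pulling back from $P$, pushing forward to $K$ and taking invariants is an equivalence $\Psi:D^b_{\SG}(P)\ra D^b(K)$. It commutes with $\Gamma$ and preserves vector bundles.

Let $L$ be an ample $\SG$-linearized line bundle on the dual $\widehat P$, and let $\mathcal P$ be the Poincar\'e bundle. The Fourier-Mukai transform of $L$ is an equivariant vector bundle $Q$ on $P$, with fibers $Q_x=H^0(\widehat P,L\otimes\mathcal P_x)$. Put $F=\Psi(Q)$. If $V$ is the standard representation of $\SG$, then
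$$\mathrm{Ext}^2(F,F)=H^2(\widehat P,\OO)^{\SG}=\big(\textstyle\bigwedge^2(V\oplus V)\big)^{\SG}$$
has dimension $1$. So does its summand $H^2(K,\OO)$, and $H^2(K,\mathcal End_0F)=0$.

\bigskip

Put $r=m/d$ and fix $g$ of cycle type $(d^r)$. For $x\in P^g$, the holomorphic Lefschetz formula gives
$$\tr(g\,|\,Q_x)=\sum_{c\in\pi_0(\widehat P^g)}a_c\,\epsilon(x,c).$$
Here $\epsilon(x,c)$ is the scalar by which $g$ acts on $\mathcal P$ over $\{x\}\times c$. The constant $a_c$ is a root of unity times $h^0(c,L)$, divided by the determinant of $1-g$ on the conormal space. In particular $a_c\neq0$.

The function $\epsilon$ is a perfect pairing between $\pi_0(P^g)$ and $\pi_0(\widehat P^g)$. Indeed, write $P=\mathrm{Lie}(P)/\Lambda$, and let $\Lambda_g$ be the coinvariants. The map $[v]\mapsto gv-v$ identifies $\pi_0(P^g)$ with the torsion subgroup of $\Lambda_g$. We have $\widehat P^g=\mathrm{Hom}(\Lambda_g,U(1))$, and $\epsilon$ is the evaluation pairing or its inverse. Thus all the Fourier coefficients of $x\mapsto\tr(g\,|\,Q_x)$ on $\pi_0(P^g)=\Gamma/d\Gamma$ are nonzero. For every character $\psi$ of $\Gamma$ of order $d$, we get
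\begin{equation}\label{fourier}
\sum_{\gamma\in\Gamma}\psi(\gamma)\tr(g\,|\,Q_{x+\gamma})\neq0.
\end{equation}

Take $x\in P^g$ general. Its stabilizer $\SG_x$ is a product of $r$ symmetric groups on $d$ letters. Let $\tau$ be the complex linear combination of representations of $\SG_x$ whose inner product with any representation is the trace of $g$. Let $\OO_{x,\tau}$ be the class in equivariant $K$-theory induced from $\OO_x\otimes\tau$, and put
$$w=\sum_{\gamma\in\Gamma}\psi(\gamma)\Psi(\OO_{x+\gamma,\tau}).$$
Since $\Psi$ is an equivalence, the Euler pairing $\int\ch(F)^\vee\ch(w)\,\mathrm{td}(K)$ is the sum (\ref{fourier}).

Choose $\psi=\chi^{\pm1}$ so that $\ch(w)\in H^*(K)_{\chi^{-1}}$. The class $w$ is supported on fibers of the Hilbert-Chow morphism, which have dimension $r(d-1)=m-r$. So the pairing involves only the components of $\ch(F)$ in $H^{\leq2(m-r)}(K)_\chi$. By Lemma \ref{cyclic}, this space is concentrated in degree $2(m-r)$.
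\end{proof}

\begin{proof}[Proof of Theorem \ref{kummot}]
As $H^2(K,\mathcal End_0F)=0$, the projective bundle $\PP(F)$ extends over a neighborhood of the origin in the Kuranishi space of $K$. Its characteristic class $\kappa(F)$ is then algebraic on every projective fiber over this neighborhood. Since $c_1(F)$ is $\Gamma$-invariant, $\kappa(F)$ and $\ch(F)$ have the same component in the line $H^{2(m-m/d)}(K)_\chi$. By Proposition \ref{bundle}, on these fibers each such line is spanned by a complex linear combination of algebraic classes.

Choose a polarization of $Y$. By \cite{AV14}, the polarized deformations of $Y$ are dense among all its deformations. So the property just obtained holds on a nonempty analytic open subset of the irreducible base of a complete polarized family containing $Y$. The relative Chow scheme has countably many components, each proper over the base, so the property holds on every fiber, and in particular on $Y$. Lemmas \ref{invariant} and \ref{cyclic} now give $\mathcal A(Y)=H^*(Y)$.
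\end{proof}

\begin{thebibliography}{OA26b}

\bibitem[Ab24]{Ab24} A. Abasheva, \emph{Shafarevich-Tate groups of holomorphic Lagrangian fibrations II}, preprint, 2024.

\bibitem[AR21]{AR21} A. Abasheva, V. Rogov, \emph{Shafarevich-Tate groups of holomorphic Lagrangian fibrations}, preprint, 2021.

\bibitem[AV14]{AV14} S. Anan'in, M. Verbitsky, \emph{Any component of moduli of polarized hyperk\"ahler manifolds is dense in its deformation space}, J. Math. Pures Appl. 101 (2014).

\bibitem[An96a]{An96} Y. Andr\'e, \emph{On the Shafarevich and Tate conjectures for hyperk\"ahler varieties}, Math. Ann. 305 (1996).

\bibitem[An96b]{An96b} Y. Andr\'e, \emph{Pour une th\'eorie inconditionnelle des motifs}, Publ. Math. IH\'ES 83 (1996).

\bibitem[Ay14]{Ay14} J. Ayoub, \emph{La r\'ealisation \'etale et les op\'erations de Grothendieck}, Ann. Sci. \'ENS 47 (2014).

\bibitem[Be83]{Be83} A. Beauville, \emph{Vari\'et\'es k\"ahl\'eriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. 18 (1983).

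\bibitem[BMS18]{BMS18} B. Bhatt, M. Morrow, P. Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 128 (2018).

\bibitem[BNS11]{BNS11} S. Boissi\`ere, M. Nieper-Wi\ss kirchen, A. Sarti, \emph{Higher dimensional Enriques varieties and automorphisms of generalized Kummer varieties}, J. Math. Pures Appl. 95 (2011).

\bibitem[BKR01]{BKR01} T. Bridgeland, A. King, M. Reid, \emph{The McKay correspondence as an equivalence of derived categories}, J. Amer. Math. Soc. 14 (2001).

\bibitem[dCM02]{dCM02} M. de Cataldo, L. Migliorini, \emph{The Chow groups and the motive of the Hilbert scheme of points on a surface}, J. Algebra 251 (2002).

\bibitem[Ch13]{Ch13} F. Charles, \emph{The Tate conjecture for $K3$ surfaces over finite fields}, Invent. Math. 194 (2013).

\bibitem[CM13]{CM13} F. Charles, E. Markman, \emph{The standard conjectures for holomorphic symplectic varieties deformation equivalent to Hilbert schemes of $K3$ surfaces}, Compos. Math. 149 (2013).

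\bibitem[CD19]{CD19} D.-C. Cisinski, F. D\'eglise, \emph{Triangulated categories of mixed motives}, Springer, 2019.

\bibitem[De72]{De72} P. Deligne, \emph{La conjecture de Weil pour les surfaces $K3$}, Invent. Math. 15 (1972).

\bibitem[De74]{De74} P. Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES 44 (1974).

\bibitem[De81]{De81} P. Deligne, \emph{Rel\`evement des surfaces $K3$ en caract\'eristique nulle}, Lecture Notes in Math. 868, 1981.

\bibitem[Fa02]{Fa02} N. Fakhruddin, \emph{On the Chow groups of supersingular varieties}, Canad. Math. Bull. 45 (2002).

\bibitem[Fl23]{Fl23} S. Floccari, \emph{On the motive of O'Grady's six dimensional hyper-K\"ahler varieties}, \'Epijournal G\'eom. Alg\'ebrique 7 (2023).

\bibitem[FFZ21]{FFZ21} S. Floccari, L. Fu, Z. Zhang, \emph{On the motive of O'Grady's ten-dimensional hyper-K\"ahler varieties}, Commun. Contemp. Math. 23 (2021).

\bibitem[Fo24]{Fo24} J. Foster, \emph{The Lefschetz standard conjectures for IHSMs of generalized Kummer deformation type in certain degrees}, Eur. J. Math. 10 (2024).

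\bibitem[FHL26]{FHL26} L. Fu, X. Huang, Z. Li, \emph{Supersingular Tate conjecture for irreducible symplectic varieties of known types: I}, arXiv:2609.38801.

\bibitem[FL21]{FL21} L. Fu, Z. Li, \emph{Supersingular irreducible symplectic varieties}, in Rationality of varieties, Progr. Math. 342, 2021.

\bibitem[FTV19]{FTV19} L. Fu, Z. Tian, C. Vial, \emph{Motivic hyper-K\"ahler resolution conjecture, I: generalized Kummer varieties}, Geom. Topol. 23 (2019).

\bibitem[Fu98]{Fu98} W. Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[Gu06]{Gu06} V. Guletski\u\i, \emph{Finite-dimensional objects in distinguished triangles}, J. Number Theory 119 (2006).

\bibitem[Ha01]{Ha01} M. Haiman, \emph{Hilbert schemes, polygraphs and the Macdonald positivity conjecture}, J. Amer. Math. Soc. 14 (2001).

\bibitem[HYZ25]{HYZ25} P. Hamacher, Z. Yang, X. Zhao, \emph{On the Tate conjecture for divisors on varieties with $h^{2,0}=1$ in positive characteristics}, J. Reine Angew. Math. (2025).

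\bibitem[HT13]{HT13} B. Hassett, Y. Tschinkel, \emph{Hodge theory and Lagrangian planes on generalized Kummer fourfolds}, Mosc. Math. J. 13 (2013).

\bibitem[Hu19]{Hu19} D. Huybrechts, \emph{Motives of isogenous $K3$ surfaces}, Comment. Math. Helv. 94 (2019).

\bibitem[IIK21]{IIK21} K. Ito, T. Ito, T. Koshikawa, \emph{CM liftings of $K3$ surfaces over finite fields and their applications to the Tate conjecture}, Forum Math. Sigma 9 (2021).

\bibitem[Ka03]{Ka03} B. Kahn, \emph{\'Equivalences rationnelle et num\'erique sur certaines vari\'et\'es de type ab\'elien sur un corps fini}, Ann. Sci. \'ENS 36 (2003).

\bibitem[KM16]{KM16} W. Kim, K. Madapusi Pera, \emph{$2$-adic integral canonical models}, Forum Math. Sigma 4 (2016).

\bibitem[La16]{La16} R. Laterveer, \emph{A family of $K3$ surfaces having finite-dimensional motive}, Arch. Math. 106 (2016).

\bibitem[LN08]{LN08} G. Laumon, B. C. Ng\^o, \emph{Le lemme fondamental pour les groupes unitaires}, Ann. of Math. 168 (2008).

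\bibitem[Li26]{Li26} N. Li, \emph{The Tate conjecture for powers of abelian fourfolds and the Hodge conjecture for powers of CM fourfolds}, arXiv:2609.27916.

\bibitem[MP15]{MP15} K. Madapusi Pera, \emph{The Tate conjecture for $K3$ surfaces in odd characteristic}, Invent. Math. 201 (2015).

\bibitem[Ma02]{Ma02} E. Markman, \emph{Generators of the cohomology ring of moduli spaces of sheaves on symplectic surfaces}, J. Reine Angew. Math. 544 (2002).

\bibitem[Ma11]{Ma11} E. Markman, \emph{A survey of Torelli and monodromy results for holomorphic-symplectic varieties}, in Complex and differential geometry, Springer, 2011.

\bibitem[Ma23]{Ma23} E. Markman, \emph{The monodromy of generalized Kummer varieties and algebraic cycles on their intermediate Jacobians}, J. Eur. Math. Soc. 25 (2023).

\bibitem[Ma24]{Ma24} E. Markman, \emph{Rational Hodge isometries of hyper-K\"ahler varieties of $K3^{[n]}$-type are algebraic}, Compos. Math. 160 (2024).

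\bibitem[Mt15]{Mt15} Y. Matsumoto, \emph{Good reduction criterion for $K3$ surfaces}, Math. Z. 279 (2015).

\bibitem[Ms05]{Ms05} D. Matsushita, \emph{Higher direct images of dualizing sheaves of Lagrangian fibrations}, Amer. J. Math. 127 (2005).

\bibitem[Ms17]{Ms17} D. Matsushita, \emph{On isotropic divisors on irreducible symplectic manifolds}, Adv. Stud. Pure Math. 74, 2017.

\bibitem[MO22]{MO22} G. Mongardi, C. Onorati, \emph{Birational geometry of irreducible holomorphic symplectic tenfolds of O'Grady type}, Math. Z. 300 (2022).

\bibitem[MR21]{MR21} G. Mongardi, A. Rapagnetta, \emph{Monodromy and birational geometry of O'Grady's sixfolds}, J. Math. Pures Appl. 146 (2021).

\bibitem[OG21]{OG21} K. O'Grady, \emph{Compact tori associated to hyperk\"ahler manifolds of Kummer type}, Int. Math. Res. Not. (2021).

\bibitem[Og79]{Og79} A. Ogus, \emph{Supersingular $K3$ crystals}, Ast\'erisque 64 (1979).

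\bibitem[OA26a]{OA26a} OpenAI, \emph{The rational Hodge conjecture for CM abelian varieties}, preprint, 2026, github.com/openai/math.

\bibitem[OA26b]{OA26b} OpenAI, \emph{Algebraicity of Kuga-Satake correspondences for $K3$ surfaces}, preprint, 2026, github.com/openai/math.

\bibitem[PR13]{PR13} A. Perego, A. Rapagnetta, \emph{Deformation of the O'Grady moduli spaces}, J. Reine Angew. Math. 678 (2013).

\bibitem[Ri14]{Ri14} U. Rie\ss, \emph{On the Chow ring of birational irreducible symplectic varieties}, Manuscripta Math. 145 (2014).

\bibitem[SV24]{SV24} A. Soldatenkov, M. Verbitsky, \emph{Hermitian-symplectic and K\"ahler structures on degenerate twistor deformations}, preprint, 2024.

\bibitem[Vo13]{Vo13} C. Voisin, \emph{The generalized Hodge and Bloch conjectures are equivalent for general complete intersections}, Ann. Sci. \'ENS 46 (2013).

\bibitem[Vo22]{Vo22} C. Voisin, \emph{Footnotes to papers of O'Grady and Markman}, Math. Z. 300 (2022).

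\bibitem[Ya23]{Ya23} Z. Yang, \emph{On irreducible symplectic varieties of $K3^{[n]}$-type in positive characteristic}, Adv. Math. (2023).

\end{thebibliography}

\end{document}
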